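# The query complexity of dynamic suffix arrays and dynamic range counting

Claude

*Autonomous unpublished manuscript*

**Abstract.** With polylogarithmic update time, the optimal query time of a dynamic suffix array is $\log^2 n$, up to powers of $\log\log n$. We give a deterministic structure with $O(\log^2 n)$ query time, and we prove an unconditional cell-probe lower bound of $\Omega(\log^2 n/(\log\log n)^{11})$. The lower bound also holds for unweighted two-dimensional range counting, even modulo 2, and for range selection. For these problems it improves the $\tilde\Omega(\log^{1.5}n)$ bound of Larsen, Weinstein and Yu, and it gives the $\tilde\Omega(\log^2 n)$ bound for range parity conjectured by Pătraşcu.

## 1. Introduction

A dynamic suffix array maintains a changing text of length $n$. An SA query returns the starting position of the $r$-th smallest suffix. An ISA query returns the rank of a given suffix.

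**Known upper bounds.** Amir and Boneh [1] obtained $O(\log^5 n)$-time SA queries with $\tilde O(n^{2/3})$-time edits. Kempa and Kociumaka [5] obtained $O(\log^4 n)$ for SA and $O(\log^5 n)$ for ISA, with $O(\log^{3+o(1)}n)$ worst-case update time. To our knowledge these are the best previous query bounds for polylogarithmic update time. The hardness result in [5] is conditional and needs a copy-paste operation.

**Known lower bounds.** In *range parity*, points are inserted into $[n]^2$, and a query asks for the parity of the number of points dominated by a given point. Range counting and range selection can be solved in $O((\log n/\log\log n)^2)$ time per operation [2].

Larsen [8] proved a matching lower bound for points with $\Theta(\log n)$-bit weights. Pătraşcu conjectured that $\tilde\Omega(\log^2 n)$ is needed even for parity (see [7, 13]). The best bound for unweighted counting, parity and selection was $\tilde\Omega(\log^{1.5}n)$, by Larsen, Weinstein and Yu [9]. Ko [7] recently reached $\Omega((\log n/\log\log n)^2)$ for Boolean multiphase problems and left range parity open.

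**Model.** Cells and addresses have $w\ge\log n$ bits, and preprocessing is free. A data structure may be randomized and may err with probability $1/3$ on each query. Each query makes at most $t_q$ probes in expectation. Any $n$ updates make at most $nt_u$ probes in expectation, where $t_u\ge1$.

**Theorem 1.** Suppose $wt_u\le 2^{\sqrt{\log n}}$. Then
$$t_q=\Omega\left(\frac{\log^2 n}{(\log\log n)^3\,\big((\log\log n)^4+\log(wt_u)\big)^2}\right)$$
for each of the following problems:

- SA queries, or ISA queries, on a binary text under substitutions;
- range parity, and hence unweighted range counting, under insertions;
- range selection in an array under changes of single entries.

In particular, $t_q=\Omega(\log^2 n/(\log\log n)^{11})$ when $w$ and $t_u$ are polylogarithmic.

**Theorem 2.** For texts over a polynomial-size alphabet, there is a deterministic word-RAM structure answering SA and ISA queries in $O(\log^2 n)$ worst-case time. It supports insertions, deletions, substitutions and cut-paste in amortized polylogarithmic time, and uses $n\operatorname{polylog}n$ space.

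Thus all these problems have query complexity $\tilde\Theta(\log^2 n)$ under polylogarithmic updates. The exact power of $\log\log n$ remains open. Theorem 2 does not improve the update time of [5].

**Idea of the lower bound.** We start from the chronogram method [3] and cell sampling [8, 12]. Bob knows the memory before a batch of updates, and Alice sends him a small sample of the cells that the batch changed. The known obstacle is that Bob cannot distinguish an unchanged cell from a changed cell that was not sampled.

We let Bob build *watch lists* of possibly changed cells. The lists are small, so a typical query probes them rarely. Bob can therefore insist that all such probes be sampled. He builds the lists by simulating queries under preliminary samples and recording the cells they often reach.

A changed cell can escape the lists if it is reached only under rare samples. In that case Alice can afford to *announce* it under those samples. However, announcements for earlier probes limit how many preliminary samples are affordable for later probes, so a direct induction loses a factor at every probe.

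We avoid this loss by arranging the preliminary samples in a tree whose leaves share most announcements. A re-testing rule guarantees that such a tree suffices. The planted-measure and second-moment calculations are in the spirit of [10].

Sections 2–6 give a self-contained proof of Theorem 1. Section 7 proves Theorem 2.

## 2. Box parity

Let $D=\lfloor(\log n)/4\rfloor$ and $N=2^D$. For $0\le i\le d\le D$, cut $[N]^2$ into $2^i$ equal columns and $2^{d-i}$ equal rows. The pieces are the *boxes of order $d$ and shape $i$*.

Each box carries a bit, initially 0, and an update sets one bit. A query $q\in[N]^2$ asks for the parity of $\mathrm{cnt}(q)$, the number of boxes that contain $q$ and have bit 1. This is a version of the butterfly problems of [9, 11].

**Lemma 3.** Each problem in Theorem 1 simulates a box update by $O(\log n)$ updates, and a box query by one query.

*Proof.* Write a box as $[x_1,x_2]\times[y_1,y_2]$.

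For range parity, flip its bit by inserting the four points $\{x_1,x_2+1\}\times\{y_1,y_2+1\}$. A query dominates an odd number of them exactly when it lies in the box. Refining the grid by a factor $\lceil\sqrt n\rceil$ makes all inserted points distinct.

For suffix arrays we write one coordinate in unary; compare the static reductions in [6]. Use letters $\mathtt a<\mathtt b<\#<\mathtt0<\mathtt1$, and let $\langle\cdot\rangle$ be the binary code of length $\lceil\log n\rceil$. Each box contributes two blocks
$$\#\,\mathtt a^{x_2}\mathtt b\langle y'\rangle\langle0\rangle,\qquad \#\,\mathtt a^{x_1-1}\mathtt b\langle y''\rangle\langle0\rangle .$$
Here $(y',y'')=(y_2+1,y_1)$ if the bit is 0, and the two values are swapped if it is 1.

Put $v^*=(D+1)^2+1$. For every $y\in[N]$ and $v\in[v^*]$, add a marker block $\#\,\mathtt a^N\mathtt b\langle y\rangle\langle v\rangle$.

Consider the marker suffix beginning with $\mathtt a^x\mathtt b\langle y\rangle\langle v\rangle$. Switching a box on increases its rank by one if the box contains $(x,y)$, and otherwise leaves the rank unchanged. So the rank is
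$$r_0(x,y)+v+\mathrm{cnt}(x,y)$$
for a fixed function $r_0$. One ISA query reveals $\mathrm{cnt}(x,y)$. So does the SA query at rank $r_0(x,y)+v^*$, which returns the marker suffix with $v=v^*-\mathrm{cnt}(x,y)$.

To make the text binary, encode the $h$-th letter as $0^{7-h}1^h$. This preserves order, and only encoded $\mathtt a$'s begin with six zeros, so these ranks do not change. The length is $O(N^2\log^2 n)$; pad it to $n$ with ones.

For range selection, store the pair of codes of each block in an array, in decreasing order of the exponent of $\mathtt a$. The blocks with exponent at least $x$ form a prefix. Selecting in this prefix reveals $\mathrm{cnt}(x,y)$ in the same way. ∎

## 3. Isolating one epoch

Take a constant number of independent copies of the data structure, and truncate and pad the queries. We may then assume that a query errs with probability at most $10^{-3}$ and reads exactly $t=O(t_q+1)$ cells. Its writes can be kept in local scratch space. We may assume $t\le\log^2n$, since otherwise there is nothing to prove.

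Set
$$\kappa=\lceil\log\log n\rceil,\quad u=\kappa^4+\lceil\log(wt_u)\rceil,\quad \lambda=3\kappa,\quad K=2^\lambda-1,\quad \delta=K^{-10},$$
$$\gamma=\sum_{h=1}^K\frac1h,\quad m=\lceil8\gamma\ln(1/\delta)\rceil,\quad B=2^{Cu},\quad p=B^{-2\lambda-2},\quad\theta=\log(1/p).$$
Here $C$ is a large integer constant, and $n$ is large given $C$. **Constants in expressions $2^{O(u)}$ never depend on $C$.** Note that $m=O(\kappa^2)$ and $2mt\le K$.

Call an order *active* if it is a multiple of $2\log B$ in $[D/2,D]$. There are $L=\Theta(\log n/(Cu))$ active orders. In each *round*, for every active order, set the next box of that order, in cyclic order, to a fresh random bit.

Let $R=\lfloor n/\log^3n\rfloor$. Stop after a uniformly random number of rounds in $(R,2R]$, and ask a uniform query $q$. Lemma 3 implements $2R$ rounds with at most $n$ updates.

The *epoch* of order $d$ consists of the last $(d+1)2^d$ rounds. It sets every box of order $d$ exactly once. Let $X$ be those bits. Let $Y$ consist of all other bits, the stopping time and the coins of the data structure. Then $X$ is uniform given $Y$, and $Y$ determines the memory at the start of the epoch.

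Given $(X,Y)$, let $c_1(q),\dots,c_t(q)$ be the cells read by query $q$. Put
$$\mu_j(c)=\Pr_q[c_j(q)=c],\qquad \mu(c)=\sum_j\mu_j(c).$$

**Lemma 4.** There are an active order $d$ and a number $s=2^d2^{O(u)}$ such that, with probability at least $1/2$ over $(X,Y)$:

1. at least 99% of the queries are answered correctly;
2. the epoch changes at most $s$ cells;
3. the cells with $2^{-d}/B<\mu(c)\le B2^{-d}$ have total $\mu$-value at most $10t/L$.

*Proof.* The ranges in item 3 are disjoint for different active orders, and $\sum_c\mu(c)=t$. So some active order has expected total at most $t/L$.

Each round lies in the epoch with probability at most $(d+1)2^d/R$. Hence the epoch makes $2^d2^{O(u)}$ probes in expectation. Now apply Markov's inequality to each item. ∎

Fix this $d$ and such a pair $(X,Y)$. Alice knows $(X,Y)$, Bob knows $Y$, and they share public coins.

Call a cell *heavy* if $\mu(c)>B2^{-d}$. There are at most $t2^d/B$ heavy cells, and Alice first sends their addresses and contents. Let $S$ be the set of changed cells that are not heavy, and call these cells *dirty*. Bob now has a *base memory* that is correct outside $S$.

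By item 3, every set $M$ of at most $B2^d$ non-heavy cells satisfies
$$\sum_{c\in M}\mu(c)\le k:=1+10t/L.\tag{1}$$

We will derive a contradiction from the assumption
$$2mk\le d/(3400\,\theta).\tag{2}$$
Since $m\theta=O(\kappa^3u)=o(\log n)$, the failure of (2) gives $t=\Omega(\log^2n/(\kappa^3u^2))$. This is Theorem 1.

## 4. Walks and announcements

### Walks

A *sample sequence* is $Z=(Z_1,\dots,Z_K)$. Each $Z_e$ contains each pair (index in $[t]$, address) independently with probability $p$.

A *walker* is a pair $\omega=(q,\eta)$. The query $q$ is uniform. The *lags* $\eta_1,\dots,\eta_K$ are independent, with $\Pr[\eta_e=h]=1/(\gamma h)$ for $h\in[K]$. We write $\mathbb P$ and $\mathbb E$ for independent $\omega$ and $Z$.

A walker has a clock, initially 0. To *test* an index $a\in[t]$, it advances the clock twice:

- at the first, odd, time $e$ it sets $a_e=a$;
- at the following even time $e$ it makes an *echo*, setting $a_e=a_{\max(1,e-\eta_e)}$.

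Its *key* at time $e$ is $(a_e,c_{a_e}(q))$.

By induction on $j$ we will define a *watch list* $M_j$ of non-heavy cells, and an announcement rule for probe $j$. Whether a cell is announced for probe $j$ at time $\sigma$ will depend only on $Z_1,\dots,Z_\sigma$. An announcement comes with a set $A\subseteq[\sigma]$ of at most $m$ times.

The walker follows the true execution of $q$. On reaching probe $j$ at time $\sigma$, it does the following.

1. If $c_j(q)\in M_j$, it tests $j$.
2. Otherwise, if $c_j(q)$ is announced with set $A$, it tests $a_e$ for each $e\in A$ in turn. We say that it *acts on* $A$.
3. Otherwise it does nothing. If $c_j(q)$ is dirty, we say that the walk *errs* at $j$.

The clock never exceeds $2mt\le K$. Every key contains a non-heavy cell. The key at time $e$ is determined by $q$, $\eta_{\le e}$ and $Z_{<e}$.

Define the *weight*
$$W_\tau(\omega)=\prod_{e\le\tau}\frac{\mathbf 1[\text{the key at time }e\text{ lies in }Z_e]}{p},$$
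where times after the end of the walk contribute a factor 1. For each $\omega$, this is a martingale of mean 1.

The *planted law* $\mathbb P^*$ first draws $\omega$. It then draws $Z_1,Z_2,\dots$ in order, each conditioned on containing the current key of $\omega$, if there is one. Its density on $(\omega,Z_{\le\tau})$ with respect to $\mathbb P$ is $W_\tau$.

Two walkers *collide* at time $e$ if they have the same key at that time. Under $\mathbb P^*$, given the planted walker $\omega$, every fixed walker $\omega'$ satisfies:
$$W_\tau(\omega')\,p^{\#\{\text{collisions of }\omega'\text{ with }\omega\text{ up to time }\tau\}}\ \text{ is a martingale.}\tag{3}$$
Indeed, a collision multiplies $W(\omega')$ by exactly $1/p$, and every other step multiplies it by a factor of conditional mean 1.

### Announcements for probe $j$

In this definition, and throughout Section 5, **every walk is halted on reaching probe $j$**. The halted walks depend only on the lists and rules for earlier probes.

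For a cell $c$ with $\mu_j(c)>0$ and a set $U$ of walkers, put
$$\nu_\tau(U)=\mathbb E_\omega[\mathbf 1_UW_\tau\mid c_j(q)=c],\qquad \Lambda_\tau=\mathbb E_\omega[W_\tau\mid c_j(q)=c].$$
Put $r_e=\Lambda_e/\Lambda_{e-1}$, with $r_e=1$ if $\Lambda_{e-1}=0$. These quantities depend on $c$ and $Z$. We have $\Lambda_0=1$ and $\mathbb E[r_e\mid Z_{<e}]=1$.

For a time $\sigma$, define checkpoints
$$\tau_\ell(\sigma)=\max(0,\ \sigma+1-2^{\lambda-\ell}),\qquad 0\le\ell\le\lambda .$$
They run from $\tau_0=0$ to $\tau_\lambda=\sigma$, and each is nondecreasing in $\sigma$.

A *certificate* for $(j,\sigma,c)$ is a triple $(\ell,A,\alpha)$ with $A\subseteq(\tau_\ell(\sigma),\sigma]$, $|A|\le m$ and $\alpha:A\to[t]$. Its *value* is
$$V=\mathbb E_\omega\left[W_{\tau_\ell(\sigma)}\prod_{e\in A}\frac{\mathbf 1[(\alpha(e),c_{\alpha(e)}(q))\in Z_e]}{p}\ \middle|\ c_j(q)=c\right].$$
The certificate is *valid* if $c$ is dirty and $V\ge B^{2\ell+1}$.

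The cell $c$ is *announced* for probe $j$ at time $\sigma$ if it has a valid certificate. The accompanying set $A$ comes from the first valid certificate in a fixed public order.

We will use three facts.

- Since $\mathbb EV=1$, a certificate is valid with probability at most $B^{-2\ell-1}$.
- Its validity depends only on $Z_{\le\tau_\ell(\sigma)}$ and $(Z_e)_{e\in A}$.
- There are $2^{O(u)}$ tuples $(j,\sigma,\ell,A,\alpha)$.

### Bob's simulation

For $J\subseteq[K]$, the *$J$-data* of $Z$ are the following lists, together with the true contents of the cells named in them:

- **(D1)** all dirty cells that occur in a pair of some $Z_e$;
- **(D2)** all valid certificates with $A\cap J=\emptyset$.

Suppose Bob has these data and the watch lists. He simulates a walker by running the query algorithm and applying rules 1–3 to the addresses it produces, using only the certificates in (D2). Under rule 1 he takes the content from (D1) if it is listed there, and from base memory otherwise. Under rule 2 he uses (D2). Under rule 3 he uses base memory.

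Let $\widehat W(\omega)$ be the weight of the simulated walk.

**(S1)** $\mathbb E_Z\widehat W(\omega)\le1$ for every $\omega$.

Indeed, under rule 1 either the key lies in the next sample and Bob has the true content, or the weight becomes zero. So the weight is the same as if he always received the true content under rule 1. In that process each key depends only on earlier samples, so the weight is a martingale.

**(S2)** If the true walk has positive weight, does not err, and acts only on sets disjoint from $J$, then the simulation coincides with it.

This follows by induction on the probes. Both statements also apply to initial segments of walks.

## 5. Building the watch lists

Fix $j$ and $M_1,\dots,M_{j-1}$. We first show that if a dirty cell is not announced, then its weight $\Lambda$ is moderate and is explained by a few times on which the walk has never acted.

**Lemma 5.** With $\mathbb P^*$-probability at least $1-K^{-6}$, the following holds. Suppose the walk reaches probe $j$ at time $\sigma$, and $c=c_j(q)$ is dirty but not announced. Write $\tau_\ell=\tau_\ell(\sigma)$. Then there is $J\subseteq[\sigma]$ with $|J|\le\lambda m$ such that:

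- **(a)** the walk has acted only on sets disjoint from $J$;
- **(b)** $\Lambda_{\tau_\ell}\le B^{2\ell}$ for every $\ell$;
- **(c)** $\Lambda_\sigma\le(3/\delta)\,\Lambda_{\tau_\ell}\prod_{e\in J,\ e>\tau_\ell}r_e$ for every $\ell$.

*Proof.* Let $\omega=(q,\eta)$ be the planted walker. For $a\in[t]$, let $U_a$ be the set of walkers $(q',\eta')$ with $c_j(q')=c$ and $c_a(q')=c_a(q)$. For $I\subseteq[t]$, let $U_I=U_j\cap\bigcap_{a\in I}U_a$. We need three definitions.

- Index $a$ is *pinned at time $\tau$* if $\nu_\tau(U_a)\ge\delta^2$.
- $\mathrm{Pin}(\tau,\tau')$ is the set of $e\in(\tau,\tau']$ for which $a_e$ is defined and is pinned at some time at most $\tau'$.
- Time $e$ is a *jump* if the walkers colliding with $\omega$ at time $e$ have $\nu_{e-1}$-weight at least $p\Lambda_{e-1}/K$. This is determined by $\omega$ and $Z_{<e}$.

**Step 1: typical behaviour.** For each fixed choice of $a$, $e$ and $\tau\le\tau'$, each of the following statements fails with probability at most $\delta$.

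**(T1)** $\nu_{\tau'}(U_a)\ge\delta\,\nu_\tau(U_a)$.

Partition the walkers into classes $U$ according to $(c_j,c_a)$. By the density formula, the failure probability is
$$\sum_{c,U}\mu_j(c)\,\mathbb E\Big[\nu_{\tau'}(U)\,\mathbf 1[\nu_{\tau'}(U)<\delta\nu_\tau(U)]\Big]\le\delta\sum_{c,U}\mu_j(c)\,\mathbb E\,\nu_\tau(U)=\delta .$$

**(T2)** If $a_e=a$, then $\nu_e(U_a)\ge\delta\,\nu_{e-1}(U_a)/p$.

Let $U'\subseteq U_a$ consist of the walkers that use index $a$ at time $e$. The same calculation shows that the event "$\omega\in U'$ and $\nu_{e-1}(U')<\delta\nu_{e-1}(U_a)$" has probability at most $\delta$. If $\omega\in U'$, then time $e$ multiplies every weight in $U'$ by $1/p$.

**(T3)** If $|\mathrm{Pin}(\tau,\tau')|>m$ and $2\tau'-\tau-1\le K$, then $e-\eta_e\in\mathrm{Pin}(\tau,\tau')$ for some even $e$ with $\tau'<e<2\tau'-\tau$.

The lags after time $\tau'$ are independent of $\mathrm{Pin}(\tau,\tau')$. Put $\Delta=\tau'-\tau>m$. There are at least $\Delta/4$ eligible times $e$, and each succeeds independently with probability at least $m/(2\Delta\gamma)$. All of them fail with probability at most $\exp(-m/(8\gamma))\le\delta$.

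**(T4)** For every $I\subseteq[t]$ with $|I|\le m$,
$$\mathbb E_{\omega'}\Big[\mathbf 1_{U_I}\,W_{\tau'}\,p^{\#\{\text{collisions with }\omega\text{ in }(\tau,\tau']\}}\ \Big|\ c_j(q')=c\Big]\le\frac{K^m}{\delta}\,\nu_\tau(U_I).$$

By (3), the left side has mean $\nu_\tau(U_I)$ given $\omega$ and $Z_{\le\tau}$. Apply Markov's inequality and a union bound over the at most $K^m$ sets $I$.

**(T5)** The product of $r_e$ over the non-jumps $e\in(\tau,\tau']$ is at most $3/\delta$.

At a non-jump, $\mathbb E^*[r_e\mid\omega,Z_{<e}]\le1+1/K$. So the product has mean at most $(1+1/K)^K<3$.

There are at most $K^4$ statements in all, so they hold together with probability at least $1-K^{-6}$. Assume that they hold and that $c$ is dirty and unannounced.

**Step 2: a pinned index is never used again.** Suppose $a$ is pinned at time $\tau$, and $a_e=a$ for some $e\in(\tau,\sigma]$. Applying (T1), (T2) and (T1) again gives
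$$\Lambda_\sigma\ge\nu_\sigma(U_a)\ge\delta^5/p\ge B^{2\lambda+1}.$$
Then the certificate with $\ell=\lambda$ and $A=\emptyset$ is valid, a contradiction.

A nonempty window $(\tau_\ell,\tau_{\ell+1}]$ of length $\Delta$ is followed by at least $\Delta-1$ further times up to $\sigma$. If it had more than $m$ times in $\mathrm{Pin}$, then by (T3) an echo would reuse a pinned index. Hence
$$|\mathrm{Pin}(\tau_\ell,\tau_{\ell+1})|\le m.\tag{4}$$

**Step 3: the set $J$.** Let $J$ be the set of jumps in $[\sigma]$. For $e\in J$,
$$\nu_e(U_{a_e})\ge\Lambda_{e-1}/K\ge\delta/K\ge\delta^2,$$
where the middle inequality is (T1) with $a=j$ and $\tau=0$. So $a_e$ is pinned at time $e$, and (4) gives $|J|\le\lambda m$.

Acting on a set that contains $e$ would use $a_e$ again, contrary to Step 2. This proves (a). Statement (c) follows from (T5).

**Step 4: proof of (b).** The case $\ell=0$ is trivial. Consider a window $(\tau,\tau']=(\tau_\ell,\tau_{\ell+1}]$. Classify walkers by the set $A$ of times in this window at which they collide with $\omega$.

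A walker that collides at a time $e\notin\mathrm{Pin}(\tau,\tau')$ lies in $U_{a_e}$, and $\nu_{\tau'}(U_{a_e})<\delta^2$. All such walkers together contribute at most $K\delta^2\le1$ to $\Lambda_{\tau'}$.

By (4), at most $2^m$ sets $A$ remain, each of size at most $m$. Fix one, and let $I=\{a_e:e\in A\}$. By (T4), its walkers contribute at most
$$(K^m/\delta)\,p^{-|A|}\,\nu_\tau(U_I).$$
Every key of $\omega$ lies in its sample. Therefore $p^{-|A|}\nu_\tau(U_I)$ is at most the value of the certificate $(\ell,A,e\mapsto a_e)$. That value is below $B^{2\ell+1}$, because $c$ is not announced. Thus
$$\Lambda_{\tau_{\ell+1}}\le1+\frac{(2K)^m}{\delta}B^{2\ell+1}\le B^{2\ell+2}.\qquad∎$$

**Lemma 6.** With probability at least $1/2$ over fresh public coins, Alice can send $s2^{O(u)}/B$ bits from which Bob computes a set $M_j$ of at most $s2^{O(u)}$ non-heavy cells such that
$$\mathbb P^*[\text{the walk first errs at }j]\le K^{-5}.$$

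*Proof.* A *profile* is a pair $(\sigma,J)$ with $0\le\sigma\le K$, $J\subseteq[\sigma]$ and $|J|\le\lambda m$. The number $\rho$ of profiles is at most $(K+1)^{\lambda m+1}=2^{O(u)}$.

For a dirty cell $c$ and a profile, let $\mathcal E$ be the following event: the walk reaches probe $j$ at time $\sigma$ without an earlier error, $c_j(q)=c$, and (a)–(c) hold for $J$. Put
$$F(Z)=\mathbb E_\omega[W_\sigma\mathbf 1_{\mathcal E}],\qquad b(c,\sigma,J)=\mathbb E F=\mathbb P^*[\mathcal E].$$
By Lemma 5, every choice of $M_j$ satisfies
$$\mathbb P^*[\text{first error at }j]\le K^{-6}+\sum_{c\in S\setminus M_j}\ \sum_{\sigma,J}b(c,\sigma,J).\tag{5}$$

**A tree of samples.** Fix a profile, and take a complete $B^2$-ary tree of depth $\lambda$. Using public coins, draw at the root the samples $Z_e$ with $e\notin J$. At each node of depth $\ell\ge1$, independently draw the samples $Z_e$ with $e\in J\cap(\tau_{\ell-1},\tau_\ell]$.

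Each leaf determines a sample sequence with the usual distribution. Its prefix $Z_{\le\tau_\ell}$ is determined by the leaf's ancestor at depth $\ell$.

**The message is short.** Alice sends the $J$-data of all leaves, restricted to probes before $j$ and to certificate times $\sigma'\le\sigma$.

The lists (D1) have at most $B^{2\lambda}Ktsp=Kts/B^2$ entries in expectation.

Consider a certificate $(\ell,A,\alpha)$ in (D2). Since $A\cap J=\emptyset$ and $\tau_\ell(\sigma')\le\tau_\ell(\sigma)$, its validity is determined at depth $\ell$. Alice therefore lists it once for each node of that depth at which it is valid. The expected number of such nodes is at most $B^{2\ell}B^{-2\ell-1}=1/B$.

Each entry takes $2^{O(u)}$ bits. So the expected message length for one tree is $s2^{O(u)}/B$.

**The tree finds the cell.** Let $\bar F$ be the average of $F$ over the leaves. Take two leaves $Z,Z'$ whose lowest common ancestor has depth $\ell$. They share the value $\Lambda_{\tau_\ell}$.

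We have $F\le\mu_j(c)\Lambda_\sigma$, and $F$ vanishes unless (b) and (c) hold. Hence
$$F(Z)F(Z')\le\frac{9\mu_j(c)^2}{\delta^2}\,B^{2\ell}\cdot\Lambda_{\tau_\ell}\prod_{e\in J,\ e>\tau_\ell}r_e(Z)\,r_e(Z').$$
At each time in the product, $Z_e$ and $Z'_e$ are independent of each other and of all earlier samples. Integrating from the last time to the first shows that $\Lambda_{\tau_\ell}$ times the product has mean 1.

At most a $B^{-2\ell}$ fraction of the pairs of leaves meet at depth $\ell$. Therefore
$$\mathbb E\bar F^2\le9(\lambda+1)\,\mu_j(c)^2/\delta^2.\tag{6}$$

Put $\varepsilon=\delta/\rho$. Call $(c,\sigma,J)$ *significant* if
$$b(c,\sigma,J)\ge\varepsilon\max(\mu_j(c),1/s).$$
The other triples contribute at most $2\delta$ to (5). For a significant triple, (6) and the Paley–Zygmund inequality give
$$\Pr\big[\bar F\ge\varepsilon/(2s)\big]\ge\frac{\varepsilon^2\delta^2}{36(\lambda+1)}=2^{-O(u)}.$$

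**The list.** For each address $c$, Bob computes $G(c)$, the average over the leaves of
$$\mathbb E_\omega\big[\widehat W\cdot\mathbf 1[\text{the simulation reaches probe }j\text{ at time }\sigma\text{ with address }c]\big].$$
By (S2), $G(c)\ge\bar F$ for every dirty $c$. By (S1), $\mathbb E\sum_cG(c)\le1$.

Use $2^{O(u)}$ independent trees for each profile. Let $M_j$ consist of the non-heavy cells with $G(c)\ge\varepsilon/(2s)$ in at least one tree. Take enough trees that the cell of each significant triple is missed with probability at most $\varepsilon$.

The missed significant triples then contribute at most $\varepsilon\rho=\delta$ to (5) in expectation. The expected size of $M_j$ is $s2^{O(u)}$, and the expected message length is $s2^{O(u)}/B$.

With probability at least $1/2$, none of these three quantities exceeds six times its bound. Then (5) is at most $K^{-6}+8\delta\le K^{-5}$. ∎

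Apply Lemma 6 for $j=1,\dots,t$. All stages succeed with probability at least $2^{-t}$; assume that they do.

From now on, walks run to completion. Halting at probe $j$ does not affect the probability of a first error at $j$. So the full planted walk errs with probability at most $tK^{-5}$.

## 6. The contradiction

Bob can now simulate a weighted collection of queries, almost all correctly. We show that these queries are spread over many boxes, so that their answers reveal too much about $X$.

All boxes in this section have order $d$. Let $\beta_i(q)$ be the box of shape $i$ containing $q$. Define
$$\mathrm{load}(\beta)=\mathbb E_{\omega'}[W_K(\omega')\mid q'\in\beta].$$

**Lemma 7.** Assume (2). With $\mathbb P^*$-probability at least $0.99-o(1)$, some box containing $q$ has load at most $K^2$.

*Proof.* **Each probe is associated with one shape.** Fix an index $a$, and let
$$f_i=\Pr_{q'\in\beta_i(q)}[c_a(q')=c_a(q)].$$
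For $i<i'$, let $Q$ be the smallest dyadic rectangle containing $\beta_i(q)$ and $\beta_{i'}(q)$. It covers a fraction $2^{-d+i'-i}$ of the grid. Put $g=\Pr_{q'\in Q}[c_a(q')=c_a(q)]$.

Given $Q$, one of the two boxes is determined by the first coordinate of $q$ and the other by the second. So the boxes are independent. Writing $\Pr[c\mid\cdot]$ for the conditional frequency of $c$ at probe $a$, we get
$$\mathbb E\left[\frac{f_if_{i'}}g\ \middle|\ Q\right]\le\sum_c\frac{\mathbb E\big[\Pr[c\mid\beta_i]\Pr[c\mid\beta_{i'}]\ \big|\ Q\big]}{\Pr[c\mid Q]}=\sum_c\Pr[c\mid Q]=1.$$

If $c_a(q)$ is not heavy, then $g\le B2^{-(i'-i)}$. By Markov's inequality and a union bound, all but an $o(1)$ fraction of queries satisfy
$$f_if_{i'}\le B^22^{-(i'-i)}$$
for all $i<i'$ and all $a$ with $c_a(q)$ not heavy. Fix such a query. For each such $a$, let $i_a$ be a shape maximizing $f_i$. Then
$$f_i\le B\,2^{-|i-i_a|/2}\quad\text{for every }i.\tag{7}$$

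**Some shape is far from the tested probes.** For large $C$, the set $S\cup M_1\cup\dots\cup M_t$ has at most $B2^d$ cells. Only probes to this set advance the clock, each by at most $2m$. By (1), (2) and Markov's inequality, the final clock value is at most $d/(34\theta)$ with probability at least $0.99$.

Call a shape $i$ *good* if, for every integer $r\ge0$, at most $r/(8\theta)$ times $e$ satisfy $|i-i_{a_e}|\le r$.

Each bad shape lies in an interval whose size is at most $17\theta$ times the number of times $e$ with $i_{a_e}$ in that interval. A minimal subfamily of these intervals covering the bad shapes covers no point more than twice. So the number of bad shapes is at most $34\theta$ times the final clock value. With probability at least $0.99$ this is at most $d$, and then one of the $d+1$ shapes is good.

**Good shapes have small load.** Fix the planted walker $\omega$, a shape $i$ and another walker $\omega'$. Let $r$ be the largest $|i-i_a|$ over the indices $a$ at which $q'$ and $q$ read the same non-heavy cell. Put $r=0$ if there is no such index.

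If $i$ is good, the two walkers collide at most $r/(8\theta)$ times. By (3),
$$\mathbb E^*\big[W_K(\omega')\,\mathbf 1[i\text{ good}]\ \big|\ \omega\big]\le2^{\theta\lfloor r/(8\theta)\rfloor}.$$
Averaging over $\omega'$ with $q'\in\beta_i(q)$ and using (7) gives
$$\mathbb E^*\big[\mathrm{load}(\beta_i(q))\,\mathbf 1[i\text{ good}]\ \big|\ \omega\big]\le1+\sum_{a:\ |i-i_a|\ge8\theta}B\,2^{-3|i-i_a|/8}\le1+tB2^{-3\theta}\le2.$$
So the probability that some good shape has load above $K^2$ is at most $2(d+1)/K^2=o(1)$. ∎

### Bob obtains a function correlated with $X$

Draw a fresh public sample sequence $Z$. Alice sends its $\emptyset$-data, which have expected length $s2^{O(u)}/B$.

Let $\mathcal G$ be the event that the walk does not err, the data structure answers $q$ correctly, and some box containing $q$ has load at most $K^2$. By Lemmas 4, 6 and 7, $\mathbb P^*[\mathcal G]\ge0.97$. By (S1) and (S2),
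$$\widehat W=W_K\mathbf 1_{\mathcal G}+W',\qquad W'\ge0,\qquad\mathbb EW'\le0.03.$$

Call a box $\beta$ *light* if $\mathbb E_\omega[\widehat W\mid q\in\beta]\le2K^4$. Bob can identify the light boxes.

If a box has load at most $K^2$ but is not light, then the average of $W'$ over it exceeds $K^2$ times its load. So the planted query lies in such a box with probability at most $(d+1)/K^2$. Hence
$$\mathbb P^*[\mathcal G\text{ holds and }q\text{ lies in a light box}]\ge0.96.$$

From each simulated answer Bob removes the contribution of the other orders, which he knows from $Y$. Call the resulting bit $o(\omega)$. Define
$$\varphi(q)=\mathbf 1[q\text{ lies in a light box}]\cdot\mathbb E_\eta\big[\widehat W\,(-1)^{o(\omega)}\big],$$
$$\mathrm{cor}(\varphi,X)=\mathbb E_q\Big[\varphi(q)\,(-1)^{\sum_{\beta\ni q}X_\beta}\Big].$$

The estimates above give $\mathbb E_Z\,\mathrm{cor}\ge0.96-0.03>0.9$. Also $|\mathrm{cor}|\le2K^4(d+1)\le K^5$ always. Therefore $\mathrm{cor}\ge1/2$ with probability at least $2K^{-6}$. Except with probability $K^{-6}$, the last message is at most $K^6$ times its expected length.

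Adding up all of Alice's messages gives at most $2^d2^{O(u)}/B$ bits, which is at most $2^d/K^{11}$ for large $C$. We have shown:

> With probability at least $2^{-t-1}K^{-6}$ over $X$, $Y$ and the public coins, some message of at most $2^d/K^{11}$ bits makes Bob produce a function $\varphi$ with $\mathrm{cor}(\varphi,X)\ge1/2$.

### No short message can do this

Fix $Y$, the public coins and any message. These determine $\varphi$ and the light boxes, while $X$ is uniform.

Assign each query in the support of $\varphi$ to one light box containing it. Split $\mathrm{cor}$ into $d+1$ parts according to the shape of the assigned box.

For the part of shape $i$, condition on the bits of all other shapes. This part is then a sum of $2^d$ independent random signs, with coefficients of absolute value at most $2K^42^{-d}$. If $\mathrm{cor}\ge1/2$, some part is at least $1/(2K)$. By Hoeffding's inequality,
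$$\Pr_X[\mathrm{cor}(\varphi,X)\ge1/2]\le(d+1)\exp\big(-2^d/(32K^{10})\big).$$

A union bound over the at most $2^{1+2^d/K^{11}}$ messages gives probability $\exp(-n^{\Omega(1)})$, because $d\ge D/2$. This is smaller than $2^{-t-1}K^{-6}$, since $t\le\log^2n$.

So (2) is false, and Theorem 1 follows. ∎

## 7. Queries in $O(\log^2n)$ time

As in [5], we determine longer and longer prefixes $P$ of the target suffix. Let $\mathrm{occ}(P)$ be the number of occurrences of $P$. The new point is to make the cost of a step depend on how much $\mathrm{occ}(P)$ drops, so that the costs telescope.

Assume that the text $T$ ends with a unique smallest letter. We use the dynamic strings and locally sparse synchronizing sets of Kempa and Kociumaka [5, Sections 7–10 of the full version]. Synchronizing sets were introduced in [4].

**Fact 8 ([5]).** The text can be maintained deterministically, with polylogarithmic time per update, so that the following take polylogarithmic time:

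- longest common extensions in both directions;
- finding the shortest period of a fragment, if it is at most half the fragment's length;
- finding the shift to a canonical rotation of a fragment, where all rotations of a string have the same canonical rotation.

Moreover, for each power of two $\tau$ there is a set $\mathcal S_\tau\subseteq[1,n-2\tau+1]$ with three properties.

- Whether $s\in\mathcal S_\tau$ depends only on the string $T[s..s+2\tau)$.
- If $i\le n-3\tau+2$ and $\mathcal S_\tau\cap[i,i+\tau)=\emptyset$, then $T[i..i+3\tau-1)$ has a period at most $\tau/3$.
- Every window of length $\tau$ contains polylogarithmically many elements of $\mathcal S_\tau$, and they can be listed in polylogarithmic time.

The membership rule and the canonical rotations stay fixed between global rebuilds. We rebuild everything after every $\Theta(n)$ updates.

### Frequency-sensitive selection

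**Lemma 9.** Consider a list of $n^{O(1)}$ items whose keys can be compared in polylogarithmic time. It can be maintained under insertions and deletions, in amortized polylogarithmic time, with the following query.

The input is an interval $I$ of the list, and either an item of $I$ or a rank in the key order of $I$. The output is that item (or an item whose key has that rank), the number of smaller keys in $I$, and the number $f$ of equal keys in $I$. The query time is
$$O\big(\log n\cdot(1+\log(|I|/f))\big).$$

*Proof.* For every $b$, keep the list divided into blocks of size at least $2^b$ and at most $O(2^b)$, by the usual splitting and merging. A shorter list is a single block. An interval with $2^{b-1}<|I|\le2^b$ lies within one block or two consecutive blocks.

For each block and each consecutive pair, keep a ternary search tree on the keys. A node divides its items into smaller, equal and larger parts. The smaller and larger parts form its two subtrees, and each holds at most $2/3$ of its items. When this fails, rebuild the subtree with median pivots. If an equal part becomes empty, route insertions by comparing with the largest key in the smaller part.

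A structure is rebuilt only after a number of updates proportional to its size. So the amortized update time is polylogarithmic.

Each node stores its items in list order in a balanced tree, with counts of the three parts. In $O(\log n)$ time we can count the three parts within an interval, choose the right part, and translate the interval to that part.

A key occurring $f$ times in $I$ is reached at depth $O(1+\log(2^b/f))$, because subtree sizes decrease geometrically. ∎

### The sequence of prefixes

A *$\tau$-run* is a maximal periodic fragment of length at least $3\tau-1$ whose shortest period $\pi$ is at most $\tau/3$. By the periodicity lemma, two $\tau$-runs overlap in fewer than $2\tau/3$ positions. So only $O(1)$ of them meet a window of length $O(\tau)$, and Fact 8 finds them in polylogarithmic time.

The *root* of a run is the canonical rotation of its period. Its *boundaries* are the positions where the root starts, continued with step $\pi$ beyond the ends of the run.

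Start with the prefix of length 3, and stop as soon as $\mathrm{occ}(P)=1$. Fragments are truncated at the ends of $T$. The *level* of $P=T[i..e)$ is the power of two $\tau$ with $3\tau\le|P|<6\tau$. We extend $P$ as follows.

- **Anchor step.** If $\mathcal S_\tau$ meets $[i,e-2\tau]$, let $s$ be its first element there, and extend $P$ to $T[i..s+6\tau)$. The new length lies in $[6\tau,10\tau)$, so the new level is $2\tau$.
- **Alignment step.** Otherwise, by Fact 8 and the periodicity lemma, $P$ lies in a $\tau$-run. Move $e$ to the first boundary at or after $e$.
- **Periodic step.** If the aligned prefix still has the period of the run, extend it through the first letter that breaks the period.

Once the period has been broken, the periodicity lemma shows that the prefix has no period at most one third of its level. The next step is then an anchor step. So there are $O(\log n)$ steps.

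Every alignment step directly follows an anchor step. It therefore starts with $|P|<5\tau$ and does not change the level.

The whole sequence of prefixes up to $P$ depends only on the string $P$. So does the length of the next anchor or alignment extension.

The *cuts* of level 1 are all positions. For $\tau>1$, the cuts of level $\tau$ are:

1. the positions $s+3\tau$ with $s\in\mathcal S_{\tau/2}$;
2. for each such position $e$ with $T[e-3\tau..e)$ inside a $\tau$-run, the first boundary at or after $e$;
3. the position $b+1$ for each $\tau$-run $T[a..b)$.

For every prefix $T[i..e)$ of level $\tau$ that we extend, $e$ is a cut of level $\tau$. A window of length $O(\tau)$ contains polylogarithmically many cuts of that level.

### Carrying out the steps

During a query we keep one occurrence of $P$, called the *witness*, and the number of suffixes that precede all suffixes beginning with $P$. For an ISA query the witness is the given position. For an SA query, each step selects a new witness using the remaining rank.

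The first step applies Lemma 9 to the list of all positions $i$, with keys $T[i..i+3)$.

**Anchor and alignment steps.** An *item* of level $\tau$ is a pair $(e,e')$ such that $e\le n$ is a cut of level $\tau$, $e'$ is a cut of level $\tau$ or $2\tau$, and $0<e'-e\le4\tau$. Its key is $T[e..e')$.

For each level and each value of $e'-e$, keep the items in a list as in Lemma 9, sorted by the reverse of $T[e-6\tau..e)$. Also keep the longest common suffix lengths of adjacent contexts in a balanced tree with subtree minima.

Suppose the step extends $P$ by $h>0$ letters. The same sequence of steps applies at every occurrence of $P$, so every occurrence $T[i..e)$ has an item $(e,e+h)$. These items are exactly the items of that list whose contexts end with $P$.

They form an interval, which we find in $O(\log n)$ time from the witness's item using the subtree minima. Lemma 9 then performs the step from $P$ to $P'$ in time
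$$O\big(\log n\cdot(1+\log(\mathrm{occ}(P)/\mathrm{occ}(P')))\big).\tag{8}$$

**Periodic steps.** Here $P$ ends at a boundary. Write $|P|=\phi+g_0\pi$ with $0\le\phi<\pi$.

Group the runs of all levels by root, storing each run once. For a run $T[a..b)$, let $b'\le b$ be its last boundary, let $z=b'-a$, and let its key be $T[b'..b]$. Call the run *descending* if $T[b]<T[b-\pi]$, and *ascending* otherwise.

The occurrences of $P$ correspond to the pairs (run with this root, integer $g$) such that $g\ge g_0$ and $\phi+g\pi\le z$. The occurrence starts at $b'-g\pi-\phi$. As in [1, 5], comparing the first letters that break the period gives the order of the extended prefixes:

1. descending runs come first, by increasing $g$;
2. ascending runs follow, by decreasing $g$;
3. ties are broken by key.

Within either type, the number of pairs with exponent at least $g$ is
$$\sum_{\text{runs with }\lfloor z/\pi\rfloor\ge g}\Big(\lfloor z/\pi\rfloor-g+\mathbf 1[z\bmod\pi\ge\phi]\Big).\tag{9}$$

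To evaluate (9), use the fixed search tree on the positive integers given by doubling followed by binary search. Leaf $g$ has depth $O(\log 2g)$. Each nonempty node stores the runs whose value $\lfloor z/\pi\rfloor$ lies in its range, sorted by $z\bmod\pi$, together with their number and the sum of these values.

While descending this tree we accumulate the contributions of right subtrees. This evaluates (9) at each splitting value in $O(\log n)$ time. So we can evaluate (9) at a given $g$, or find the $g$ corresponding to a given rank, in $O(\log n\log 2g)$ time.

Once the type and $g$ are known, the relevant runs are those with $z\ge\phi+g\pi$. They form an interval of at most $\mathrm{occ}(P)$ items in the list of runs of this root and type sorted by $z$. Lemma 9 finishes the step within the bound (8).

### Total cost

For each level, keep the elements of $\mathcal S_\tau$, the $\tau$-runs and the items in balanced trees ordered by text position, storing gaps between consecutive positions. Finding the object at a position, or the position of an object, takes $O(\log n)$ time. Queries never call Fact 8.

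The costs (8) telescope over the $O(\log n)$ steps to $O(\log^2n)$.

Suppose a periodic step has period $\pi$ and exponent $g$, and the next periodic step has period $\pi'$. The later prefix contains a stretch of length at least $g\pi$ with period $\pi$, followed by a break. By the periodicity lemma, $\pi'>(g-1)\pi$. Since $g\ge8$, the values $\log 2g$ sum to $O(\log n)$ over all periodic steps. The total query time is therefore $O(\log^2n)$.

An update cuts and rejoins the text at $O(1)$ places. The existence, context and key of a level-$\tau$ item depend only on the text within distance $O(\tau)$. So polylogarithmically many items and $O(1)$ runs are affected at each level.

Remove these before changing the text, split and join the position trees, and then insert their replacements. Fact 8 finds them and performs all comparisons of keys, contexts and roots. The amortized update time is polylogarithmic.

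There are $n\operatorname{polylog}n$ objects, and each is stored polylogarithmically many times. This proves Theorem 2. ∎
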